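\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide,enumitem}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=(\roman*),ref=\roman*}

\newcommand{\fol}{\mathscr{F}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Db}{\overline{\mathbb{D}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Net}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\title[Hyperbolic entropy of foliations on surfaces]{The hyperbolic entropy of a generic foliation of the projective plane is four}
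\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the hyperbolic entropy of Dinh, Nguy\^en and Sibony for all holomorphic foliations of the projective plane with degree at least $2$ and non-degenerate singularities: it is equal to $4$. More generally, on any compact complex surface, a Brody-hyperbolic foliation with non-degenerate singularities has entropy at most $4$, with equality if its canonical bundle has non-zero self-intersection.

We also show that the harmonic measure of a generic foliation of the plane has entropy at most $3$. Hence, the variational principle fails for these foliations.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial vector field on $\C^2$ extends to a singular holomorphic foliation of $\PP^2$. If the degree is at least $2$ and the singular points are non-degenerate, which is the generic situation, then every leaf is covered by the disk, by the work of Glutsyuk~\cite{Glu} and Lins Neto~\cite{LN}. The Poincar\'e distance can then serve as a time, and much of ergodic theory has been carried over to this setting. For a generic foliation, Forn\ae ss and Sibony~\cite{FS} proved that the harmonic measure is unique, Nguy\^en~\cite{Ngu} computed its Lyapunov exponent, and Deroin, Dupont and Kleptsyn~\cite{DDK} found a formula for its transverse dimension.

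This article deals with the entropy that Dinh, Nguy\^en and Sibony~\cite{DNSI,DNSII} attach to this time. Let $\phi_x\colon\D\to L_x$ be a uniformization of the leaf through $x$, with $\phi_x(0)=x$, and let $\D_R$ be the disk of hyperbolic radius $R$. Set
\begin{equation}\label{defdR}
d_R(x,y)=\inf_{\theta\in\R}\ \sup_{\xi\in\Db_R}d\big(\phi_x(\xi),\phi_y(e^{i\theta}\xi)\big).
\end{equation}
If $N(R,\eps)$ is the number of $d_R$-balls of radius $\eps$ needed to cover the foliated space, the \emph{hyperbolic entropy} $h(\fol)$ is the exponential growth rate of $N(R,\eps)$, for small $\eps$. A harmonic measure $\mu$ has likewise an entropy $h(\mu)$ and local entropies $h^\pm(\mu,x)$.

These numbers have proved hard to estimate. The main theorem of~\cite{DNSII} is that $h(\fol)$ is finite for Brody-hyperbolic foliations with linearizable singularities on compact surfaces. Bacher extended this to non-degenerate singularities~\cite{Bac3}, and proved the lower bound $2$ in the singular setting~\cite{Bac4}. More recently~\cite{Bac5}, he compared the entropy of a suspension with the entropy of its holonomy in the sense of Ghys, Langevin and Walczak~\cite{GLW}, and obtained exact values when the holonomy group is cyclic. For foliations of $\PP^2$, these works give $2\leq h(\fol)<+\infty$. Our main result is the exact value.

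\begin{thm}\label{thmP2}
Let $\fol$ be a holomorphic foliation of degree $d\geq2$ on $\PP^2$, all the singularities of which are non-degenerate. Then $h(\fol)=4$.
\end{thm}

The value depends neither on the foliation nor on its degree. Since the canonical bundle $K_\fol$ is $\mathcal O(d-1)$, Theorem~\ref{thmP2} is a special case of the following statement.

\begin{thm}[Theorems~\ref{upper} and~\ref{lower} below]\label{thmmain}
Let $\fol$ be a Brody-hyperbolic foliation with non-degenerate singularities on a compact complex surface.
\begin{enumerate}
\item For all $\eps>0$ and $R\geq1$, we have $N(R,\eps)\leq C_\eps Re^{4R}$. In particular, $h(\fol)\leq4$.
\item If $K_\fol^2\neq0$, there is $c>0$ such that $N(R,\eps)\geq ce^{4R}$ for all small $\eps$ and all $R\geq1$. In particular, $h(\fol)=4$.
\end{enumerate}
\end{thm}

The hypothesis in (ii) cannot be dropped: a product of two curves of genus at least $2$, foliated by one of the factors, has entropy $2$.

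Next, we turn to measures. Dinh, Nguy\^en and Sibony~\cite[Section~4]{DNSI} asked whether the variational principle $h(\fol)=\sup_\mu h(\mu)$ holds, and Bacher~\cite{Bac5} proved it for suspensions with cyclic holonomy. On $\PP^2$, it fails generically.

\begin{thm}[Theorem~\ref{measure} below]\label{thmmes}
Let $\fol$ be a foliation of degree $d\geq2$ on $\PP^2$, with hyperbolic singularities and no foliated cycle. Its unique harmonic measure $\mu$ satisfies $h^+(\mu,x)\leq3$ almost everywhere, and $h(\mu)\leq3<4=h(\fol)$.
\end{thm}

Let us outline the proofs. Two effects separate nearby leaves. The first one is the holonomy. In complex codimension one, the square of its derivative is a Jacobian. A change of variables then shows that the mean square of the largest derivative up to time $r$ grows essentially no faster than the area of $\D_r$ (Proposition~\ref{meansquare}). So the typical expansion is at most about $e^{r/2}$. The second effect is the variation of the conformal structure, which is absent for suspensions. Two leaves at distance $\delta$ differ by a quasiconformal deformation, and this deformation moves the points of $\D_R$ by about $\delta e^R$. The second effect is the stronger one. Typical Bowen balls thus look like round balls of radius $e^{-R}$, and $4$ is the real dimension of the surface. For the lower bound, we have to exclude that the deformation is trivial to first order almost everywhere. In that case, the projective structures given by the uniformization of the leaves would vary holomorphically, and a residue computation would give $K_\fol^2=0$.

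The comparison of two leaves by an orthogonal projection followed by a Beltrami equation comes from~\cite{DNSI,DNSII}, see also~\cite{Bac1,Bac3}. We make it sharp by means of Ahlfors' variational formula~\cite{Ahl}, and we replace the successive refinements of coverings used in these works by an area estimate, in the spirit of Gromov~\cite{Gro}. The link between the variation of the Fuchsian projective structure and the deformation class is classical in Teichm\"uller theory. The residue computation follows Bott's method~\cite{Bott}, and is a variant of the index theorem of Deroin and Guillot~\cite{DG} for foliated projective structures. Theorem~\ref{thmmes} also uses the main result of~\cite{DDK}.

Section~\ref{secfol} contains the definitions and the local study of the singularities. Section~\ref{secqc} gives two estimates in the disk. In Section~\ref{seccomp}, we bound the holonomy and compare the uniformizations of nearby leaves. Theorem~\ref{thmmain} is proved in Section~\ref{secent}, and Theorem~\ref{thmmes} in Section~\ref{secmes}.

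\subsection*{Notations}
The Poincar\'e metric $g_P$ has curvature $-1$. Its distance and area are $d_P$ and $dA_P$, while $dA$ is the Euclidean area. For $\xi\in\D$, we write $|\xi|_P=d_P(0,\xi)$, so that
\[e^{-|\xi|_P}\leq1-|\xi|\leq2e^{-|\xi|_P},\]
and $\D_R=\{|\xi|_P<R\}$. The closed Euclidean disk of center $t$ and radius $\rho$ is $D(t,\rho)$.

The letters $C$ and $c$ stand for positive constants, whose values may vary. They depend only on the foliation and on fixed choices, unless a subscript or the text says otherwise. We write $a\asymp b$ for $cb\leq a\leq Cb$.

\section{Foliations, singularities and hyperbolic entropy}\label{secfol}

\subsection{Foliations and their entropy}
Let $M$ be a compact complex surface, and $d$ the distance of a Hermitian metric on $M$. A foliation $\fol$ is given by local holomorphic vector fields with isolated zeros, which differ by non-vanishing factors. They are the local frames of a line bundle $T_\fol$. Its dual is $K_\fol$, and $K_\fol^2=\int_Mc_1(K_\fol)^2$. We denote by $E$ the finite set of singular points, and by $M^*$ its complement. A singular point is \emph{non-degenerate} if the linear part of the vector field is invertible.

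The foliation is \emph{Brody-hyperbolic} if every leaf is covered by $\D$, and if the uniformizations are uniformly Lipschitz from $(\D,d_P)$ to $(M,d)$. This holds under the hypotheses of Theorem~\ref{thmP2}, see~\cite{Glu,LN,DNSII}. \emph{From now on, $\fol$ is Brody-hyperbolic and its singularities are non-degenerate.} The leafwise Poincar\'e metric is then continuous on $M^*$~\cite{Bac1}, so that $\phi_x$ depends continuously on $x$, up to a rotation. In particular, the functions that we integrate below are measurable.

\begin{defn}[See~\cite{DNSI,DNSII}]
Formula~\eqref{defdR} defines a distance $d_R\geq d$ on $M^*$. Let $B_R(x,\eps)$ be its open balls, and $N(R,\eps)$ the least number of balls of radius $\eps$ that cover $M^*$. The \emph{hyperbolic entropy} is
\[h(\fol)=\sup_{\eps>0}\limsup_{R\to+\infty}\frac1R\log N(R,\eps).\]
\end{defn}

One may add the points of $E$, with constant maps $\phi_x$, without changing $h(\fol)$. The hyperbolic translation from $\zeta$ to $\zeta'$ moves the points at distance at most $R$ from $\zeta$ by at most $e^Rd_P(\zeta,\zeta')$. Hence, for any uniformization $\phi$ of a leaf,
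\begin{equation}\label{leafwise}
d_R(\phi(\zeta),\phi(\zeta'))\leq Ce^Rd_P(\zeta,\zeta').
\end{equation}

\subsection{An adapted metric}
Near a singular point, we choose coordinates $x=(x_1,x_2)$ and a generator $v(x)=Ax+O(\|x\|^2)$ of $\fol$, such that either $A$ is diagonal, or $A=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. We set $j=0$ in the first case and $j=1$ in the second one. Fix a smooth function $\ell\geq1$ on $M^*$, called the \emph{depth}, with $\ell=-\log\|x\|$ near each singular point. Near such a point, define $\kappa$ by
\[|x_1|^2+\kappa^{2j}|x_2|^2=e^{-2\kappa}.\]
Then $\kappa=\ell$ if $j=0$, and $\kappa\leq\ell\leq\kappa+\log\kappa$ if $j=1$. Fix a Hermitian metric $g$ on $M^*$ such that, near each singular point,
\[g=e^{2\kappa}\left(|dx_1|^2+\kappa^{2j}|dx_2|^2\right).\]
It dominates a multiple of the ambient metric.

\begin{lem}\label{boxes}
Near $E$, we have $|v|_g\asymp1$, and the sets $\{n\leq\kappa\leq n+1\}$ have bounded $g$-volume. Moreover, each $p\in M^*$ is the center of a holomorphic flow box $\chi_p\colon(3\D)^2\to M^*$, with coordinates $(z,t)$ and plaques $\{t=\mathrm{const}\}$, such that the following holds.
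\begin{enumerate}
\item The metric $\chi_p^*g$ is equivalent to the Euclidean one and has bounded derivatives of every order, uniformly in $p$. On the box, $\ell\asymp\ell(p)$.
\item There is a countable set $\Net\subset M^*$ such that the sets $\chi_p(\D^2)$, $p\in\Net$, cover $M^*$, and the sets $\chi_p((3\D)^2)$, $p\in\Net$, have bounded overlap.
\end{enumerate}
\end{lem}

\begin{proof}
Away from $E$, the first point follows from compactness. For $p$ near $E$, put $x_1=e^{-\kappa(p)}x_1'$ and $x_2=e^{-\kappa(p)}\kappa(p)^{-j}x_2'$, so that $p$ lies on the unit sphere. On the shell $1/4\leq\|x'\|\leq4$, the function $k=\kappa-\kappa(p)$ solves
\[|x_1'|^2+(1+k/\kappa(p))^{2j}|x_2'|^2=e^{-2k}.\]
So $k$ is bounded with all its derivatives, uniformly in $p$, and the shell contains $\{|k|\leq1\}$. There, $g=e^{2k}\left(|dx_1'|^2+(1+k/\kappa(p))^{2j}|dx_2'|^2\right)$. As $p$ tends to $E$, the field $v$ tends to $Ax'$ if $j=0$, and to $x'$ if $j=1$. This gives the first two claims, and the rectification theorem gives (i) with uniform constants. Finally, $\kappa$ is Lipschitz for $g$, so the $g$-balls of a given radius have bounded volume. A maximal $c$-separated set for $g$ therefore satisfies (ii), if $c$ is small.
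\end{proof}

In particular, the changes of coordinates between these boxes are defined on neighborhoods of uniform size, and their transverse components have derivative $\asymp1$.

\subsection{Depth along the leaves}
By~\cite[Proposition~4.2]{Bac1}, which extends~\cite[Proposition~3.3]{DNSII}, one has $\|\phi_x'(0)\|\asymp d(x,E)\,(1+|\log d(x,E)|)$. In our notations, this reads
\begin{equation}\label{poincare}
g\asymp\ell^2g_P\qquad\text{along the leaves.}
\end{equation}
Since $v\cdot\ell$ is bounded near $E$, it follows that $\log\ell$ is Lipschitz along the leaves for $g_P$. We need two more properties.

\begin{lem}\label{depth}
\begin{enumerate}
\item\label{deep} For every $\eps>0$, there is $C_\eps$ such that if $\ell(x)\geq C_\eps e^R$, then $\phi_x(\Db_R)$ lies within distance $\eps$ of one singular point.
\item\label{recur} For every $x\in M^*$, the mean of $\sqrt{\ell\circ\phi_x}$ on the circle $\partial\D_r$ is bounded independently of $r$.
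\end{enumerate}
\end{lem}

\begin{proof}
Near $E$, let $\zeta$ be the time of $v$ along the leaves. Then
\[\ell_\zeta=-\frac{\langle v,x\rangle}{2\|x\|^2},\qquad\ell_{\zeta\bar\zeta}=-\frac{\|v\|^2\|x\|^2-|\langle v,x\rangle|^2}{2\|x\|^4}.\]
So $\ell$ is leafwise superharmonic near $E$, and $2|\ell_\zeta|^2-\ell_{\zeta\bar\zeta}=\|v\|^2/(2\|x\|^2)\geq c$.

(i) Fix $L$ so large that $\{\ell\geq L\}$ is a union of small disjoint punctured balls, of radius less than $\eps$, around the singular points. Assume that $\ell(x)/L$ is large. Let $r$ be the first radius such that $u=\ell\circ\phi_x$ takes the value $L$ on $\partial\D_r$; if there is none, we are done. As $\log u$ is Lipschitz, $r\geq3$ and $u\geq c\ell(x)$ on $\partial\D_1$. The minimum principle on $\D_r\setminus\D_1$ gives $u(\xi)\geq c\ell(x)\log(\tanh(r/2)/|\xi|)$. Hence $u\geq c\ell(x)e^{-r}$ on $\partial\D_{r-1}$, and then on $\partial\D_r$ with another constant. Thus $\ell(x)\leq CLe^r$, which forces $r>R$ if $C_\eps>CL$.

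(ii) Near $E$, the formulas above give $(\sqrt\ell)_{\zeta\bar\zeta}\leq-c\ell^{-3/2}$. By~\eqref{poincare}, the Poincar\'e Laplacian satisfies $\Delta_P\sqrt\ell\leq C-c\sqrt\ell$ on all of $M^*$. So the mean $m(r)$ satisfies
\[(m'\sinh r)'\leq(C-cm)\sinh r,\qquad|m'|\leq C'm.\]
Let $m_0=\max(m(0),C/c)$. If $m(r_0)=m_0$ and $m>m_0$ on $(r_0,r]$, then $m'\sinh$ decreases on this interval, and $m'(s)\leq C'm_0e^{r_0-s}$ there. Hence $m(r)\leq(1+C')m_0$.
\end{proof}

\section{Some quasiconformal geometry}\label{secqc}

We use the following classical facts. A $K$-quasiregular map $f\colon\D\to\D$ satisfies the Schwarz lemma~\cite[Theorem~11.2]{Vuo}
\begin{equation}\label{qrschwarz}
d_P(f(\xi),f(\xi'))\leq K\big(d_P(\xi,\xi')+\log4\big).
\end{equation}
For a Beltrami coefficient $\gamma$ on $\D$, let $w=w^\gamma$ be the quasiconformal homeomorphism of $\Db$ with coefficient $\gamma$ that fixes $0$ and $1$. If $K$ is its dilatation, Mori's theorem gives $|w(z)|\geq(|z|/16)^K$. For every finite $q'$, the norm $\|w_z-1\|_{L^{q'}(\D)}$ tends to $0$ with $\|\gamma\|_\infty$. See~\cite[Chapters~III.C and~V.C]{Ahl} for these two facts.

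\subsection{Beltrami coefficients of slow growth}

\begin{lem}\label{beltrami}
Let $\beta\in(0,1/4]$. Consider coefficients $\gamma$ with compact support in $\D$, such that $\|\gamma\|_\infty$ is small enough in terms of $\beta$, and $|\gamma(z)|\leq\lambda(1-|z|)^{\beta-1}$.
\begin{enumerate}
\item\label{belt1} We have $|w^\gamma-\id|\leq C_\beta\lambda$ on $\Db$.
\item\label{belt2} Let $\gamma_\sigma$ be such coefficients, for small $\sigma\in\C^*$, with $\lambda=O(|\sigma|)$. Assume that, as $\sigma\to0$, $\|\gamma_\sigma\|_\infty\to0$ and $\gamma_\sigma/\sigma$ converges pointwise. Then, uniformly on $\Db$,
\[w^{\gamma_\sigma}=\id+\sigma a+\bar\sigma b+o(|\sigma|).\]
The functions $a$ and $b$ are continuous on $\Db$, the function $b$ is holomorphic on $\D$, and the Fourier coefficients of $a|_{\partial\D}$ of index at least $2$ vanish.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $q>1$ with $q(2-\beta)<2$, and let $q'$ be the conjugate exponent. We may assume that $K\leq5/4$ and $\|w_z\|_{L^{q'}}\leq C$. Then $|z/w^2|\leq C|z|^{-3/2}$. We start from Ahlfors' formula
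\[w(\zeta)=\zeta+I(\zeta)-I(0)-\zeta\,(I(1)-I(0)),\]
\[I(\zeta)=-\frac1\pi\int_\D\frac{\gamma w_z}{z-\zeta}\,dA-\frac{\zeta^2}\pi\int_\D\overline{\left(\frac{z\gamma w_z}{w^2}\right)}\frac{dA}{1-\bar z\zeta}.\]
Let us recall its proof. The first integral is the area term of the Cauchy--Pompeiu formula for $w$. Up to an affine function of $\zeta$, the boundary term is $\zeta^2$ times $\frac1{2i\pi}\oint\frac{w\,dz}{z^2(z-\zeta)}$. Since $|w|=|z|=1$ on the circle, the conjugate of the latter is $\frac1{2i\pi}\oint\frac{z\,dz}{w(1-z\bar\zeta)}$. Stokes' theorem turns it into the second integral. The affine function is determined by $w(0)=0$ and $w(1)=1$.

The two kernels
\[\frac{(1-|z|)^{\beta-1}}{|z-\zeta|}\qquad\text{and}\qquad\frac{(1-|z|)^{\beta-1}}{|z|^{3/2}\,|1-\bar z\zeta|}\]
are bounded in $L^q(\D)$, uniformly in $\zeta\in\Db$. Indeed, the integral of $(1-|z|)^{q(\beta-1)}$ on the intersection of $\D$ with a disk of radius $\rho$ is $O(\rho^{2-q(1-\beta)})$, and one sums over dyadic annuli centered at $\zeta$. For the second kernel, one also uses $3q<4$ and $|1-\bar z\zeta|\geq\max(|z-\zeta|,1-|z|)$. H\"older's inequality gives $|I|\leq C_\beta\lambda$, hence (i).

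In case (ii), the function $(1-|z|)^{1-\beta}\gamma_\sigma w_z/\sigma$ converges in $L^{q'}$, by dominated convergence and because $w_z\to1$ in $L^{q'}$. So does its product with $|z|^{3/2}z/w^2$, a factor which is bounded and converges pointwise. By H\"older's inequality again, the two terms of $I$, divided by $\sigma$ and by $\bar\sigma$ respectively, converge uniformly on $\Db$. The first term is holomorphic outside the support of $\gamma_\sigma$ and vanishes at infinity, so its Fourier coefficients of non-negative index vanish. The second one is holomorphic on $\D$. The normalization only adds affine functions.
\end{proof}

\subsection{Holomorphic maps that contract little}

\begin{lem}\label{rotation}
For every $c>0$, there is $C>0$ such that the following holds for large $r$. Let $\Theta$ be a holomorphic map from a neighborhood of $\Db_r$ to $\D$, with $\Theta(0)=0$ and $\Theta^*g_P\geq c^2g_P$. Then, for some $\theta\in\R$,
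\[|\Theta(\xi)-e^{i\theta}\xi|\leq Cre^{-r}\qquad\text{for }|\xi|\leq1-Cre^{-r}.\]
\end{lem}

\begin{proof}
On $\partial\D_r$, the metric $\Theta^*g_P$ is at least the Poincar\'e metric of the disk of Euclidean radius $1+4c^{-1}e^{-r}$. Both have curvature $-1$, so by the maximum principle this inequality holds on $\D_r$. Therefore, the image of any path from $0$ to $\partial\D_r$ has Poincar\'e length at least $r'=r-C$. Lifting the radii of $\D_{r'}$, we get a holomorphic map $\Xi\colon\D_{r'}\to\D_r$ with $\Xi(0)=0$ and $\Theta\circ\Xi=\id$.

The Schwarz lemma, applied to $\Theta$ and to $\Xi$, gives
\[\tanh(r/2)\leq|\Xi(\zeta)/\zeta|\leq\coth(r'/2).\]
So the real part of $\log(\Xi(\zeta)/\zeta)$ is $O(e^{-r})$, and its derivative is $O\big(e^{-r}/(\tanh(r'/2)-|\zeta|)\big)$. Integrating, we find $\Xi(\zeta)=e^{-i\theta}\zeta+O(re^{-r})$ on $\Db_{r'-1}$. By Rouch\'e's theorem, $\Xi(\D_{r'-1})$ contains $\{|\xi|\leq1-Cre^{-r}\}$, and the estimate follows.
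\end{proof}

\section{Comparing nearby leaves}\label{seccomp}

\subsection{Mean square of the holonomy}
Endow the normal bundle $TM^*/T_\fol$ with the norm $|\cdot|_N$ induced by $g$. Let $J(x,\xi)$ be the norm of the derivative of the holonomy along $\phi_x([0,\xi])$, and set
\[H_r(x)=\sup_{\xi\in\Db_r}J(x,\xi)\geq1.\]
For $p\in\Net$, we identify $t\in3\D$ with the point $\chi_p(0,t)$, and we write $H_{r,p}(t)$ for $H_r(\chi_p(0,t))$ when $p$ has to be specified. The goal of this subsection is the following estimate.

\begin{prop}\label{meansquare}
For $r\geq1$ and $L\geq2$,
\[\sum_{p\in\Net,\ \ell(p)\leq L}\ \frac1{\ell(p)^2}\int_{2\D}H_{r,p}^2\,dA\leq Ce^r(r+\log L).\]
\end{prop}

Let $V$ be the measure on $M^*$ given in flow boxes by $dV=|\partial_t|_N^2\,dA_P(z)\,dA(t)$. By~\eqref{poincare}, it is comparable to $\ell^{-2}$ times the volume of $g$. The proof needs two lemmas. The first one is the change of variables under inversion in the groupoid of leafwise paths.

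\begin{lem}\label{transport}
For every Borel function $F\geq0$ on $M^*$,
\[\int_{M^*}\int_{\D_r}J(x,\xi)^2F(\phi_x(\xi))\,dA_P(\xi)\,dV(x)=A_P(\D_r)\int_{M^*}F\,dV.\]
\end{lem}

\begin{proof}
The pairs $(x,\xi)$ parametrize the homotopy classes of leafwise paths. The set of these classes is covered by countably many charts $(z,z',t)$, one for each chain of boxes in a countable atlas. Here, $(z,t)$ is the origin of the path in the first box, and $(z',t')$ is its end in the last one, with $t'$ a holomorphic function of $t$. In such a chart, the measure $dA_P(\xi)\,dV(x)$ is $|\partial_t|_N^2\,dA_P(z)\,dA_P(z')\,dA(t)$. Its product with $J^2$ is $|\partial_{t'}|_N^2\,dA_P(z)\,dA_P(z')\,dA(t')$, which is the same measure for the reversed paths. Since reversing a path preserves $|\xi|_P$, the lemma follows.
\end{proof}

\begin{lem}\label{local}
There is $r_0\in(0,1)$ such that $\int_{\{\ell\leq L\}}H_{r_0}^2\,dV\leq C\log L$ for all $L\geq2$.
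\end{lem}

\begin{proof}
The function $H_{r_0}$ is bounded away from $E$, so we work near a singular point and write $\ell=\ell(x)$. By~\eqref{poincare}, the holonomies in the definition of $H_{r_0}(x)$ are induced by the flow $\exp(\zeta v)$ with $|\zeta|\leq\delta\ell$, where $\delta=Cr_0$ is as small as we wish. Put $x'=\exp(\zeta v)x$ and $y=e^{\zeta A}x$. By Gr\"onwall's lemma and variation of constants,
\[\|x\|^{5/4}\leq\|y\|\leq\|x\|^{3/4},\qquad\|x'-y\|\leq\|x\|^{3/2}.\]
Along the orbit, $\operatorname{div}v=\tr A+O(\|x\|^{1/2})$. So the Jacobian determinant of the flow has modulus $\asymp|e^{\zeta\tr A}|$. The flow preserves $v$, and $|v|_g\asymp1$. Therefore,
\[J\asymp|e^{\zeta\tr A}|\,e^{2\kappa(x')-2\kappa(x)}.\]

Assume that $j=1$. Then $y=e^\zeta(x_1+\zeta x_2,x_2)$, and
\[e^{-\kappa(x')}\asymp|y_1|+\ell|y_2|\asymp|e^\zeta|\,(|x_1|+\ell|x_2|)\asymp|e^\zeta|\,e^{-\kappa(x)}.\]
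Hence $J\asymp1$. By Lemma~\ref{boxes}, the $V$-measure of the neighborhood is at most $C\sum n^{-2}$, and we are done.

Assume that $j=0$, and put $\ell_i=-\log|x_i|$. By symmetry, we only consider the region $\ell_2\geq\ell_1$, where $\ell_1-1\leq\ell\leq\ell_1$. We have
\[J\asymp\frac{\|x\|^2}{|x_1x_2|}\cdot\frac{|y_1y_2|}{\|y\|^2},\qquad\frac{|y_1y_2|}{\|y\|^2}\leq\min\left(1,\left|\frac{y_2}{y_1}\right|\right)\leq\min\left(1,e^{2\ell_1-\ell_2}\right),\]
if $\delta$ is small. Since $dV\asymp\ell^{-2}\|x\|^{-4}dA(x_1)\,dA(x_2)$, the integral is at most
\[C\int_1^{L+1}\int_{\ell_1}^{+\infty}\min\left(1,e^{2(2\ell_1-\ell_2)}\right)d\ell_2\,\frac{d\ell_1}{\ell_1^2}\leq C\log L.\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{meansquare}]
If $d_P(\xi,\xi_0)\leq r_0$, then $J(x,\xi_0)\leq J(x,\xi)H_{r_0}(\phi_x(\xi))$. Averaging over such $\xi$, we get
\[H_r(x)^2\leq C\int_{\D_{r+1}}J(x,\xi)^2H_{r_0}(\phi_x(\xi))^2\,dA_P(\xi).\]
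If $\ell(x)\leq L$, then $\ell\leq Le^{Cr}$ on $\phi_x(\D_{r+1})$. The two lemmas give
\[\int_{\{\ell\leq L\}}H_r^2\,dV\leq Ce^r\int_{\{\ell\leq Le^{Cr}\}}H_{r_0}^2\,dV\leq Ce^r(r+\log L).\]
Finally, $H_{r,p}(t)\leq CH_{r+C}(\chi_p(z,t))$ for $|z|<1$ and $|t|<2$, and $dV\asymp\ell(p)^{-2}dA(z)\,dA(t)$ in the box. We conclude since the boxes have bounded overlap.
\end{proof}

It is convenient to gather all times in a single function. On the transversal $2\D$ of the box $\chi_p$, set
\[W_p=\sum_{k\geq1}e^{-2k/3}H_{k,p},\]
and extend it by $0$ to $\C$. Let $G_p$ be its centered Hardy--Littlewood maximal function, so that $\|G_p\|_{L^2}\leq C\|W_p\|_{L^2}$. Both functions are bounded from below on $\Db$ by a positive constant. The Cauchy--Schwarz inequality gives $W_p^2\leq C\sum_ke^{-7k/6}H_{k,p}^2$. Hence,
\begin{equation}\label{sumG}
\sum_{p\in\Net,\ \ell(p)\leq L}\ \frac1{\ell(p)^2}\int G_p^2\,dA\leq C\log L.
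\end{equation}

\subsection{Following a leaf}\label{subsecfollow}
Fix $p\in\Net$, a point $t\in\Db$ of its transversal, and a uniformization $\phi_t$. The constants below do not depend on these choices. For $\xi\in\D$, let $\hol_\xi$ be the holonomy along $\phi_t([0,\xi])$, from the transversal of $\chi_p$ to that of $\chi_{\phi_t(\xi)}$. It is a germ at $t$, with $\hol_\xi(t)=0$. Fix a small constant $\eps_0\in(0,1)$.

\begin{defn}
A closed disk $B\subset2\D$ centered at $t$ \emph{follows $t$ up to time $r$} if, for all $\xi\in\Db_r$, the germ $\hol_\xi$ extends holomorphically to a neighborhood of $B$, with $|\hol_\xi|\leq\eps_0$ on $B$.
\end{defn}

At a point $q\in M^*$, the $g$-geodesics orthogonal to the leaf sweep out a small disk, which meets each nearby plaque exactly once. We call this intersection the \emph{projection} of $q$ on the plaque. In any box of Lemma~\ref{boxes}, the projection of $(z,t_1)$ on the plaque $t_2$ is $(\pi(z),t_2)$, with
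\begin{equation}\label{proj}
\pi(z)=z+(t_2-t_1)\,\pi_1(z,t_1)+O(|t_2-t_1|^2).
\end{equation}
Here, $\partial_t+\pi_1\partial_z$ spans the complex line orthogonal to the leaf. The estimate holds in $\mathscr C^1$ norm with respect to $z$, with uniform constants.

Suppose that $B$ follows $t$ up to time $r$, and let $s\in B$. For $\xi\in\Db_r$, let $\psi_s(\xi)$ be the projection of $\phi_t(\xi)$ on the plaque $\hol_\xi(s)$ of the box $\chi_{\phi_t(\xi)}$. If $\xi'$ is close to $\xi$, then $\hol_{\xi'}$ is the composition of $\hol_\xi$ with a change of boxes. This is true near $t$, hence on $B$. So the plaques match, and $\psi_s\colon\Db_r\to L_s$ is a smooth map. By~\eqref{proj}, \eqref{poincare} and Lemma~\ref{boxes}, it satisfies
\begin{equation}\label{shadow}
d(\phi_t(\xi),\psi_s(\xi))\leq C|\hol_\xi(s)|,\qquad\ell\circ\psi_s\asymp\ell\circ\phi_t,\qquad\psi_s^*g_P\asymp g_P,
\end{equation}
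and its Beltrami coefficient is
\begin{equation}\label{gamma}
\gamma_s(\xi)=n(\xi)\hol_\xi(s)+O(|\hol_\xi(s)|^2),
\end{equation}
where $n$ is bounded and does not depend on $s$.

The next lemma shows that the derivative of the holonomy only has to be controlled on a circle.

\begin{lem}\label{follow}
There is $C_1>0$ and, for each $\delta\in(0,1)$, there is $\eps_\delta>0$ with the following property. Let $B\subset2\D$ be a closed disk centered at $t$, and $r\geq0$. If
\[I=\int_{\partial B}H_{(1+\delta)r+C_1}(s)\,|ds|\leq\eps_\delta,\]
then $B$ follows $t$ up to time $r$, and $|\hol_\xi|\leq CI$ on $B$ for all $\xi\in\Db_r$.
\end{lem}

\begin{proof}
Fix $\eps'\leq\eps_0$ so small that $|\hol_\xi(s)|\leq\eps'$ makes the dilatation of $\psi_s$ at $\xi$ less than $1+\delta$. Call $r'\in[0,r]$ \emph{good} if $B$ follows $t$ up to time $r'$ with $|\hol_\xi|\leq\eps'$. Since $H\geq1$, the radius of $B$ is at most $I$. So $0$ is good if $\eps_\delta$ is small.

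Let $r'$ be good and $s\in B$. Write $\psi_s=\phi_s\circ\tau$ on $\Db_{r'}$, with $|\tau(0)|_P\leq C$. In the hyperbolic metric of the disk $\D_{r'}$, the points of $\Db_{r'-1}$ are at distance at most $r'+C$ from $0$. We apply~\eqref{qrschwarz} to these points, and we use that $\tau$ is Lipschitz, by~\eqref{shadow}, for the other ones. This gives $|\tau(\xi)|_P\leq(1+\delta)r+C_1$ on $\Db_{r'}$, for a suitable $C_1$. Near $s$, the map $\hol_\xi$ is the holonomy along $\phi_s([0,\tau(\xi)])$, read in two boxes. Hence,
\[|\hol_\xi'(s)|\leq CH_{(1+\delta)r+C_1}(s),\qquad s\in B,\ \xi\in\Db_{r'}.\]
So $\hol_\xi(\partial B)$ has length at most $CI$. By the maximum principle, and since $\hol_\xi(t)=0$, we get $|\hol_\xi|\leq CI$ on $B$.

If $\eps_\delta$ is small, this bound is much less than $\eps'$. Composing with changes of boxes, we see that $\min(r'+\eta,r)$ is good. The number $\eta>0$ does not depend on $r'$, because $\phi_t(\Db_r)$ is compact in $M^*$. Thus $r$ is good, and the lemma follows.
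\end{proof}

\begin{defn}
Let $\beta\in(0,1/4]$ and let $\lambda>0$ be small. A closed disk $B$ centered at $t$ is \emph{$(\beta,\lambda)$-admissible} if it follows $t$ up to time $r=(1+\beta)\log(1/\lambda)$, with
\[|\hol_\xi|\leq\lambda e^{(1-\beta)|\xi|_P}\quad\text{on }B,\qquad\xi\in\Db_r.\]
\end{defn}

The right hand side is at most $\lambda^{\beta^2}$. We take $\beta=1/4$ except in Section~\ref{secmes}.

\begin{cor}\label{admissible}
There are $C_2,\lambda_0>0$ such that the following holds. For $0<\rho\leq1/4$, set
\[\Lambda(t,\rho)=\frac{C_2}\rho\int_{D(t,2\rho)}W_p\,dA.\]
If $\Lambda(t,\rho)\leq\lambda\leq\lambda_0$, then $D(t,\rho)$ is $(1/4,\lambda)$-admissible. Moreover, $\Lambda(t,\rho)\leq C\rho\,G_p(u)$ for all $u\in D(t,\rho)$.
\end{cor}

\begin{proof}
In polar coordinates, we find a disk $B$ centered at $t$, of radius between $\rho$ and $2\rho$, with $\int_{\partial B}W_p\,|ds|\leq\lambda/C_2$. We have $H_{9r/8+C_1}\leq Ce^{3r/4}W_p$ for all $r\geq0$, and $\lambda e^{3r/4}\leq\lambda^{1/16}$ for $r\leq\frac54\log(1/\lambda)$. So Lemma~\ref{follow} applies with $\delta=1/8$ to each of these $r$, and it gives the required bound if $C_2$ is large. The last claim follows from $D(t,2\rho)\subset D(u,3\rho)$.
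\end{proof}

\subsection{Comparing the uniformizations}
In this subsection, constants may depend on $\beta$.

\begin{prop}\label{compare}
Let $B$ be a $(\beta,\lambda)$-admissible disk centered at $t$, with $\lambda$ small enough in terms of $\beta$, and let $s\in B$. Extend $\gamma_s$ by $0$ outside $\Db_r$, and set $w=w^{\gamma_s}$. One can write $\psi_s=\varphi_s\circ\tau_s$, with $\varphi_s$ a uniformization of $L_s$ and $\tau_s(0)=0$, so that the following holds.
\begin{enumerate}
\item\label{comp1} For $|\xi|\leq1-\lambda^{1+\beta/2}$, we have $|\tau_s(\xi)-w(\xi)|\leq\lambda^{1+\beta/2}$ and $|\tau_s(\xi)-\xi|\leq C\lambda$.
\item\label{comp2} For all $\xi\in\D$, we have $d(\phi_t(\xi),\varphi_s(\xi))\leq C\lambda e^{|\xi|_P}$.
\item\label{comp3} For all $z,z'\in\Db$ and $R\geq0$,
\[d_R\big(\chi_p(z,t),\chi_p(z',s)\big)\leq Ce^R\left(\lambda+\frac{|z-z'|}{\ell(p)}\right).\]
\end{enumerate}
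\end{prop}

\begin{proof}
(i) By~\eqref{gamma}, $|\gamma_s(\xi)|\leq C\lambda(1-|\xi|)^{\beta-1}$ and $\|\gamma_s\|_\infty\leq C\lambda^{\beta^2}$. So Lemma~\ref{beltrami} gives $|w-\id|\leq C\lambda$. The dilatation $K$ of $w$ satisfies $(K-1)r\leq1$ for small $\lambda$. By~\eqref{qrschwarz}, applied to $w$ and $w^{-1}$,
\begin{equation}\label{radial}
\big||w(\xi)|_P-|\xi|_P\big|\leq C,\qquad\xi\in\Db_r.
\end{equation}
Start with any uniformization $\varphi_s$ such that $\varphi_s(0)=\psi_s(0)$. The map $\Theta=\tau_s\circ w^{-1}$ is holomorphic on $w(\D_r)$, and fixes $0$. Let $\xi\in\D_{r-1}$. Since $\tau_s^*g_P\asymp g_P$, the map $\tau_s$ has an inverse branch sending $\tau_s(\xi)$ to $\xi$, defined on a hyperbolic disk of fixed radius around $\tau_s(\xi)$. Its composition with $w$ is an inverse branch of $\Theta$, with values in $\D$. By the Schwarz lemma, $\Theta^*g_P\geq c^2g_P$ at $w(\xi)$. By~\eqref{radial}, this inequality thus holds on some $\Db_{r-C}$.

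We now apply Lemma~\ref{rotation}. After changing $\varphi_s$ by a rotation, we have $|\Theta-\id|\leq Cr\lambda^{1+\beta}$ on $\{|\zeta|\leq1-Cr\lambda^{1+\beta}\}$. By~\eqref{radial}, this disk contains $w(\xi)$ whenever $|\xi|\leq1-\lambda^{1+\beta/2}$. As $\tau_s=\Theta\circ w$ and $r=O(\log(1/\lambda))$, this proves (i).

(ii) Since $M$ is bounded, we may assume that $\lambda e^{|\xi|_P}$ is small. Then (i) gives $d_P(\tau_s(\xi),\xi)\leq C\lambda e^{|\xi|_P}$, so that $d(\psi_s(\xi),\varphi_s(\xi))\leq C\lambda e^{|\xi|_P}$. We conclude with~\eqref{shadow}.

(iii) Let $f_t,f_s\colon3\D\to\D$ be the lifts of the plaques $t$ and $s$ of $\chi_p$ by $\phi_t$ and $\varphi_s$. We choose them so that $f_t(0)=0$ and
\begin{equation}\label{lifts}
f_s(\pi(z))=\tau_s(f_t(z)),\qquad|z|\leq2,
\end{equation}
where $\pi$ is the projection~\eqref{proj} from the first plaque to the second one. By~\eqref{poincare}, these lifts are $C/\ell(p)$-Lipschitz with values in $(\D,d_P)$. Moreover, $|s-t|\leq C|\hol_0(s)|\leq C\lambda$. With $\zeta=f_t(z)$ and $\zeta'=f_s(z')$, we deduce from (i) that $|\zeta|_P\leq C$ and $d_P(\zeta,\zeta')\leq C(\lambda+|z-z'|/\ell(p))$. By (ii), $d_R(\phi_t(\zeta),\varphi_s(\zeta))\leq C\lambda e^R$. It remains to apply~\eqref{leafwise} to $\varphi_s$.
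\end{proof}

\section{Computing the entropy}\label{secent}

\subsection{The upper bound}

\begin{thm}\label{upper}
For all $\eps>0$ and $R\geq1$, we have $N(R,\eps)\leq C_\eps Re^{4R}$.
\end{thm}

\begin{proof}
We may assume that $\eps$ is small. By Lemma~\ref{depth}\eqref{deep}, the points of depth at least $C_\eps e^R$ are covered by one Bowen ball for each singular point. The other points lie in the boxes $\chi_p(\D^2)$ with $p\in\Net$ and $\ell(p)\leq L$, where $L=C_\eps'e^R$. Fix such a $p$, and put $\lambda=c\eps e^{-R}$ with $c$ small.

Since $W_p\in L^2$, the continuous function $\Lambda(t,\cdot)$ tends to $0$ at $0$. For $t\in\Db$, let $\rho(t)$ be the largest $\rho\leq1/4$ such that $\Lambda(t,\rho)\leq\lambda$. By Corollary~\ref{admissible}, the disk $D(t,\rho(t))$ is $(1/4,\lambda)$-admissible. If $\rho(t)<1/4$, then $\Lambda(t,\rho(t))=\lambda$, so that $G_p\geq c\lambda/\rho(t)$ on this disk. If $\rho(t)=1/4$, this inequality also holds, since $G_p$ is bounded from below on $D(t,1/4)$. By Vitali's lemma, $\Db$ is covered by disks $D(t_i,\rho(t_i))$ such that the $D(t_i,\rho(t_i)/5)$ are disjoint. Each of the latter contributes at least $c\lambda^2$ to $\int G_p^2$. So there are at most $C\lambda^{-2}\int G_p^2\,dA$ of them.

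Next, choose a $\lambda\ell(p)$-dense set $\{z_k\}$ in $\Db$. Since $\lambda\ell(p)\leq C_\eps$, we can take it of cardinality at most $C_\eps\lambda^{-2}\ell(p)^{-2}$. By Proposition~\ref{compare}\eqref{comp3}, the Bowen balls of radius $\eps$ centered at the points $\chi_p(z_k,t_i)$ cover $\chi_p(\D^2)$. Summing over $p$ and using~\eqref{sumG}, we obtain
\[N(R,\eps)\leq\operatorname{card}E+\frac{C_\eps}{\lambda^4}\sum_{\ell(p)\leq L}\frac1{\ell(p)^2}\int G_p^2\,dA\leq C_\eps Re^{4R}.\qedhere\]
\end{proof}

\subsection{Variation of the Fuchsian projective structure}
In a flow box with coordinates $(z,t)$, lift the plaque $t$ to a map $f_t$ with values in $\D$, by a uniformization of its leaf. The Schwarzian derivative
\[S(z,t)=\frac{f_t'''}{f_t'}-\frac32\left(\frac{f_t''}{f_t'}\right)^2\]
does not depend on the lift. It is continuous, holomorphic in $z$, and it transforms as a projective connection under changes of flow boxes. In particular, being holomorphic in $(z,t)$ is a property that does not depend on the coordinates.

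\begin{prop}\label{residue}
If $S$ is holomorphic on $M^*$, then $K_\fol^2=0$.
\end{prop}

\begin{proof}
Choose a smooth Hermitian metric on the line bundle $T_\fol\to M$, such that $|v|=1$ near each singular point. In a flow box, put $u=\log|\partial_z|^2$, and let $\iota$ be the contraction with $\partial_z$. The form $\omega=\partial\db u$ is globally defined, vanishes near $E$, and $\int\omega^2=-4\pi^2K_\fol^2$. We define four objects on $M^*$ by their expressions in the frame $\partial_z$ and its dual:
\[Q=u_{zz}-\tfrac12u_z^2-S,\qquad\alpha=\iota\omega=\db u_z,\qquad\nabla\alpha=\partial\alpha-\partial u\wedge\alpha,\qquad\vartheta=dz+\vartheta_1dt.\]
The first one is a difference of projective connections, hence a section of $K_\fol^{\otimes2}$. The next two are forms with values in $K_\fol$, and $\nabla$ is the $(1,0)$ part of the Chern connection. The last one is a $(1,0)$-form with values in $T_\fol$, namely a smooth projection of $TM^*$ onto $T_\fol$. We choose it to be the Euclidean orthogonal projection near $E$. So
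\[\Omega=\vartheta\wedge\nabla\alpha+Q\,\vartheta\wedge\db\vartheta\]
is a global $(2,1)$-form on $M^*$.

We have $\db\nabla\alpha=\omega\wedge\alpha$ and, because $\db S=0$, also $\iota\nabla\alpha=\db Q$. As $\db\vartheta=\db\vartheta_1\wedge dt$, we have $\iota\db\vartheta=0$ and $\db\vartheta\wedge\db\vartheta=0$. Any $(2,2)$-form $\eta$ equals $\vartheta\wedge\iota\eta$. In particular, $\db\vartheta\wedge\nabla\alpha=\vartheta\wedge\db\vartheta\wedge\db Q$ and $\omega^2=2\vartheta\wedge\omega\wedge\alpha$. Therefore,
\[d\Omega=\db\vartheta\wedge\nabla\alpha-\vartheta\wedge\omega\wedge\alpha+\db Q\wedge\vartheta\wedge\db\vartheta=-\tfrac12\omega^2.\]

Near a singular point, take flow boxes with $\partial_z=v$. There, $\alpha=0$, $Q=-S$, and $\vartheta\wedge\db\vartheta=O(\|x\|^{-3})$. The map $\zeta\mapsto\exp(\zeta v)x$ is defined for $|\zeta|\leq c\ell(x)$. It lifts to a map $f$ with values in $\D$ such that $f(0)=0$ and, by~\eqref{poincare}, $|f'(0)|\asymp1/\ell(x)$. Cauchy's estimates give $S(x)=O(\ell(x)^{-2})$. So the integral of $\Omega$ on the sphere $\{\|x\|=\eps\}$ tends to $0$ with $\eps$. By Stokes' theorem, $\int\omega^2=0$.
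\end{proof}

We now compute the derivative of $S$ with respect to $\bar t$. Let $p\in\Net$, and let $t\in\D$ be such that $G_p(t)<+\infty$, which is true almost everywhere. For $s\neq t$ close to $t$, the disk $D(t,|s-t|)$ is $(1/4,\lambda)$-admissible with $\lambda=CG_p(t)|s-t|$, by Corollary~\ref{admissible}. By~\eqref{gamma}, $\gamma_s(\xi)/(s-t)$ tends to $n(\xi)\hol_\xi'(t)$ as $s\to t$. Lemma~\ref{beltrami}\eqref{belt2} and Proposition~\ref{compare}\eqref{comp1} provide functions $a_t$ and $b_t$ such that
\begin{equation}\label{expansion}
\tau_s(\xi)=\xi+(s-t)\,a_t(\xi)+\overline{(s-t)}\,b_t(\xi)+o(|s-t|),
\end{equation}
uniformly for $|\xi|\leq1-\lambda^{9/8}$. For $s=t$, we put $\varphi_t=\psi_t=\phi_t$ and $\tau_t=\id$.

\begin{lem}\label{nontrivial}
If $K_\fol^2\neq0$, there is $p\in\Net$ such that the set of $t\in\D$ with $G_p(t)<+\infty$ and $b_t'''\not\equiv0$ is not negligible.
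\end{lem}

\begin{proof}
Fix $p$, and $t$ with $G_p(t)<+\infty$. The lifts $f_s$ of~\eqref{lifts} are holomorphic and bounded by $1$ on $3\D$. So~\eqref{lifts} and~\eqref{proj} give $|f_s-f_t|\leq C\lambda$ on $2\D$. Since $|f_t'|\geq c_p$ there, Cauchy's estimates yield
\begin{equation}\label{lipS}
|S(z,s)-S(z,t)|\leq C_pG_p(t)\,|s-t|,\qquad z\in\D,
\end{equation}
when $\lambda$ is small. As $S$ is bounded on $\Db^2$, this holds in fact for all $s\in\Db$. Inserting~\eqref{expansion} in~\eqref{lifts}, we find that, uniformly for $|z|\leq3/2$,
\[f_s=f_t+(s-t)\,\tilde a+\overline{(s-t)}\;b_t\circ f_t+o(|s-t|),\qquad\tilde a=a_t\circ f_t-\pi_1f_t'.\]
The function $\tilde a$ is holomorphic, as one sees by letting $s-t$ tend to $0$ through real values. The Schwarzian derivative is a holomorphic operator, and its differential at $f_t$ in the direction $b_t\circ f_t$ is $(b_t'''\circ f_t)(f_t')^2$. Hence, $S(z,\cdot)$ is differentiable at $t$, and
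\[\frac{\partial S}{\partial\bar t}(z,t)=b_t'''(f_t(z))\,f_t'(z)^2.\]

By~\eqref{lipS}, the difference quotients of $S$ in the variable $t$ are dominated by an integrable function. So this derivative, which exists almost everywhere, is also the derivative in the sense of distributions. If the lemma were false, we would have $\db S=0$ on each $\chi_p(\D^2)$, and $S$ would be holomorphic. This contradicts Proposition~\ref{residue}.
\end{proof}

\subsection{The lower bound}

\begin{prop}\label{smallballs}
Let $t\in\D$ be such that $G_p(t)<+\infty$ and $b_t'''\not\equiv0$, and let $x=\chi_p(z,t)$ with $z\in\D$. There is an integer $k\geq1$ such that, for all $R\geq0$ and $y\in M^*$,
\begin{equation}\label{contained}
d_R(x,y)\leq1/k\quad\Longrightarrow\quad d(x,y)\leq ke^{-R}.
\end{equation}
\end{prop}

\begin{proof}
In this proof, constants may depend on $x$. Assume the contrary. There are $y_n$ and $R_n$ with $d_{R_n}(x,y_n)\to0$ and $e^{R_n}d(x,y_n)\to+\infty$. Then $y_n\to x$ and $R_n\to+\infty$. Write $y_n=\chi_p(z_n,s_n)$, and let $\varphi_n$, $\psi_n$, $\tau_n$, $\lambda_n$ be the objects attached to $s_n$ above. Put $\zeta=f_t(z)$ and $\zeta_n=f_{s_n}(z_n)$, so that $\zeta_n\to\zeta$. By definition of $d_{R_n}$, there are $m_n\in\Aut(\D)$ with $m_n(\zeta)=\zeta_n$ and
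\begin{equation}\label{close}
\sup_{d_P(\xi,\zeta)\leq R_n}d\big(\phi_t(\xi),\varphi_n(m_n(\xi))\big)\longrightarrow0.
\end{equation}
By Proposition~\ref{compare}\eqref{comp2}, $\varphi_n$ tends to $\phi_t$ locally uniformly. So any limit value $m$ of $(m_n)$ satisfies $\phi_t\circ m=\phi_t$ and $m(\zeta)=\zeta$. Hence $m_n\to\id$. Set
\[\delta_n=|s_n-t|+\sup_{\Db}|m_n-\id|\longrightarrow0.\]
Then $\lambda_n\leq C\delta_n$. By Proposition~\ref{compare}\eqref{comp2} again,
\[d(x,y_n)=d\big(\phi_t(\zeta),\varphi_n(m_n(\zeta))\big)\leq C\delta_n.\]
Therefore, $\delta_ne^{R_n}\to+\infty$.

After extraction, $(s_n-t)/\delta_n$ tends to some $\sigma\in\C$, and $(m_n-\id)/\delta_n$ tends uniformly to a polynomial $q$ of degree at most $2$, with $|\sigma|+\sup_{\Db}|q|=1$. Set
\[X=\sigma a_t+\bar\sigma b_t-q.\]
This function is continuous on $\Db$, and it does not vanish identically on $\partial\D$. This is clear if $\sigma=0$. Otherwise, its Fourier coefficients of index at least $3$ are those of $\bar\sigma b_t$, and they are not all zero since $b_t'''\not\equiv0$. Choose a closed arc $I\subset\partial\D$, of positive length, on which $X$ does not vanish.

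By Lemma~\ref{depth}\eqref{recur} and Markov's inequality, there is $L$ such that for every $\rho\in(0,1)$, the arc $\rho I$ contains a point where $\ell\circ\phi_t\leq L$. Let $A$ be a large constant, to be chosen, and pick such a point $\xi_n$ on $(1-A\delta_n)I$. For large $n$, we have $A\delta_n\geq\lambda_n^{9/8}$, so~\eqref{expansion} applies at $\xi_n$. It gives
\[\tau_n(\xi_n)-m_n(\xi_n)=\delta_n\big(X(\xi_n)+o(1)\big).\]
Both points are within $C\delta_n$ of $\xi_n$, and $1-|\xi_n|=A\delta_n$. Thus, for large $n$,
\[c/A\leq d_P\big(\tau_n(\xi_n),m_n(\xi_n)\big)\leq C/A,\]
where $c$ and $C$ do not depend on $A$, provided that $A$ is large.

The point $\psi_n(\xi_n)=\varphi_n(\tau_n(\xi_n))$ stays in the compact set $\{\ell\leq CL\}$. We fix $A$ so large that $\varphi_n(m_n(\xi_n))$ lies in the central plaque of the box around $\psi_n(\xi_n)$. On such plaques, the ambient distance and the Poincar\'e distance are comparable. So $d(\psi_n(\xi_n),\varphi_n(m_n(\xi_n)))$ is bounded away from $0$. On the other hand, by~\eqref{shadow} and admissibility,
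\[d(\phi_t(\xi_n),\psi_n(\xi_n))\leq C\lambda_n(A\delta_n)^{-3/4}\longrightarrow0.\]
Finally, $d_P(\xi_n,\zeta)\leq\log(1/\delta_n)+C\leq R_n$ for large $n$. This contradicts~\eqref{close}.
\end{proof}

\begin{thm}\label{lower}
If $K_\fol^2\neq0$, there is $c>0$ such that $N(R,\eps)\geq ce^{4R}$ for all small $\eps$ and all $R\geq1$.
\end{thm}

\begin{proof}
Let $Y_k$ be the set of points $x$ that satisfy~\eqref{contained} for all $R$ and $y$. By Lemma~\ref{nontrivial} and Proposition~\ref{smallballs}, the union of the $Y_k$ is not negligible in $M$. So some $Y_k$ has positive outer volume. A maximal subset of $Y_k$ with mutual distances greater than $ke^{-R}$ has at least $ce^{4R}$ elements. By~\eqref{contained}, their mutual $d_R$-distances exceed $1/k$. If $\eps\leq1/(2k)$, a Bowen ball of radius $\eps$ contains at most one of them.
\end{proof}

This completes the proof of Theorem~\ref{thmmain}. On $\PP^2$, we have $K_\fol^2=(d-1)^2\neq0$, which gives Theorem~\ref{thmP2}.

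\begin{rem}
A Kodaira fibration has $K_\fol^2>0$, hence entropy $4$, although its holonomy is trivial. So the comparison of $h(\fol)-2$ with the entropy of the holonomy, proved in~\cite{Bac5} for suspensions, does not extend to all compact laminations.
\end{rem}

\section{Entropy of the harmonic measure}\label{secmes}

\subsection{Harmonic measure and transverse dimension}
In this section, $\fol$ is a foliation of degree $d\geq2$ on $\PP^2$. We assume that it has no foliated cycle, and that its singularities are \emph{hyperbolic}, that is, the eigenvalues at each of them are not $\R$-collinear. These conditions hold on a real Zariski dense open set of foliations. By~\cite{FS}, $\fol$ has a unique harmonic probability measure $\mu$. In a box $\chi_p$, it reads
\[d\mu=u_t(z)\,dA_P(z)\,d\nu(t),\]
where the $u_t$ are positive harmonic functions with $u_t(0)=1$. By Harnack's inequality, $\mu$ is comparable to $dA\otimes\nu$ on $(2\D)^2$, with constants that depend on $p$.

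\begin{thm}[Deroin--Dupont--Kleptsyn~\cite{DDK}]\label{thmDDK}
There is a number $\Delta$, with $0<\Delta\leq\frac{d-1}{d+2}$, such that in every flow box, for $\nu$-almost every $t$,
\[\lim_{\rho\to0}\frac{\log\nu(D(t,\rho))}{\log\rho}=\Delta.\]
\end{thm}

This number is the Furstenberg entropy divided by the absolute value of the Lyapunov exponent. It is positive because there is no foliated cycle.

\begin{defn}[See~\cite{DNSI,Bac4}]
The \emph{local upper entropy} of $\mu$ at $x$ is
\[h^+(\mu,x)=\sup_{\eps>0}\limsup_{R\to+\infty}-\frac1R\log\mu(B_R(x,\eps)).\]
Let $N(R,\eps,\delta)$ be the least number of Bowen balls $B_R(x,\eps)$ whose union has measure at least $1-\delta$. The \emph{entropy} of $\mu$ is
\[h(\mu)=\sup_{\eps,\delta>0}\limsup_{R\to+\infty}\frac1R\log N(R,\eps,\delta).\]
\end{defn}

\subsection{Failure of the variational principle}

\begin{thm}\label{measure}
We have $h^+(\mu,x)\leq3$ for $\mu$-almost every $x$, and $h(\mu)\leq3$.
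\end{thm}

\begin{proof}
Fix $p\in\Net$ and $\sigma>1/\Delta$; note that $\sigma>1$. Choose $\delta\in(0,1)$ with $\sigma(\Delta-\delta)>1+\delta$, and put $\rho_k=e^{-\sigma k}$. For large $k$, let $Z_k$ be the set of $t\in\D$ such that
\[\int_{D(t,2\rho_k)}H_{(1+\delta)k+C_1}^2\,dA>\frac{\eps_\delta^2}{4\pi}.\]
If $t\notin Z_k$, the Cauchy--Schwarz inequality provides a circle centered at $t$, of radius between $\rho_k$ and $2\rho_k$, to which Lemma~\ref{follow} applies. So $D(t,\rho_k)$ follows $t$ up to time $k$.

Let $T_n$ be the set of $t$ such that $\nu(D(t,\rho))\leq\rho^{\Delta-\delta}$ for all $\rho\leq1/n$. By Theorem~\ref{thmDDK}, almost every $t$ belongs to some $T_n$. By Proposition~\ref{meansquare}, a $5\rho_k$-separated subset of $Z_k\cap T_n$ has at most $Cke^{(1+\delta)k}$ elements, with $C$ depending on $p$ and $\delta$. Taking a maximal one, we get, for large $k$,
\[\nu(Z_k\cap T_n)\leq Cke^{(1+\delta)k}\rho_k^{\Delta-\delta}.\]
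This is summable in $k$. By the Borel--Cantelli lemma, $\nu$-almost every $t\in\D$ belongs to finitely many $Z_k$. Fix such a $t$, which also satisfies the conclusion of Theorem~\ref{thmDDK}. By the Schwarz lemma, there is $c_t>0$ such that every $\hol_\xi$ is holomorphic on $D(t,c_te^{-\sigma|\xi|_P})$, and satisfies there
\[|\hol_\xi(s)|\leq c_t^{-1}e^{\sigma|\xi|_P}|s-t|.\]

Let $\beta\in(0,1/4]$, let $\lambda$ be small and $r=(1+\beta)\log(1/\lambda)$. On the disk $B=D(t,c_t\lambda^{\beta^2}e^{-\sigma r})$, we have for all $\xi\in\Db_r$
\[|\hol_\xi|\leq\lambda^{\beta^2}e^{-\sigma(r-|\xi|_P)}\leq\lambda^{\beta^2}e^{-(1-\beta)(r-|\xi|_P)}=\lambda e^{(1-\beta)|\xi|_P}.\]
So $B$ is $(\beta,\lambda)$-admissible. Take $x=\chi_p(z,t)$ with $z\in\D$, and $\lambda=c_\beta\eps e^{-R}$ with $c_\beta$ small and $R$ large. By Proposition~\ref{compare}\eqref{comp3}, the ball $B_R(x,\eps)$ contains $\chi_p(D(z,\lambda)\times B)$. Its measure is thus at least $c_p\lambda^2\nu(B)$, and
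\[h^+(\mu,x)\leq2+\Delta\big(\beta^2+\sigma(1+\beta)\big).\]
Letting $\beta\to0$, and $\sigma\to1/\Delta$ along a sequence, we get $h^+(\mu,x)\leq3$ almost everywhere.

Finally, fix $\eps>0$ and $h>3$. The set of points $x$ with $\mu(B_R(x,\eps/2))\geq e^{-hR}$ has measure tending to $1$ as $R\to+\infty$. A maximal subset of it with mutual $d_R$-distances at least $\eps$ has at most $e^{hR}$ elements, and the Bowen balls of radius $\eps$ centered at these points cover it. Hence $h(\mu)\leq3$.
\end{proof}

Together with Theorem~\ref{thmP2}, this proves Theorem~\ref{thmmes}.

\begin{rem}
We do not determine $h(\mu)$, nor whether the upper and lower local entropies of $\mu$ agree. When $K_\fol^2=0$, we only prove the upper bound $h(\fol)\leq4$.
\end{rem}

\end{document}
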